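\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\sK}{\mathsf K}
\newcommand{\Pois}{\operatorname{Pois}}
\newcommand{\Gum}{\operatorname{Gum}}
\newcommand{\supp}{\operatorname{supp}}
\title{\bfseries Connectivity threshold of the complex Ginibre\\ and spherical ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
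\maketitle

\begin{abstract}
Let \(T_n\) be the longest bulk edge of the minimal spanning tree of the
eigenvalues of an \(n\times n\) complex Ginibre matrix with entries of variance
one. For independent uniform points, Penrose proved that the longest edge of the
tree equals the largest nearest-neighbour distance with high probability. We
show that this fails for eigenvalues. The ratio \(T_n/(\log n)^{1/4}\) tends to
an explicit constant \(1.492\ldots\), whereas the nearest-neighbour constant is
\(\sqrt2\). The longest edge cuts off a round island of about
\(0.31\sqrt{\log n}\) eigenvalues, and its length has Gumbel fluctuations. The
same results hold for the connectivity threshold of the spherical ensemble.
\end{abstract}

\section{Introduction and main results}

\subsection{The two ensembles and their geometric graphs}

Let \(\xi_n\) be the set of eigenvalues of an \(n\times n\) matrix with
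independent standard complex Gaussian entries. Ginibre \cite{Ginibre} showed that
their joint density is proportional to
\begin{equation}\label{eq:jpdf}
 \prod_{1\le i<j\le n}|z_i-z_j|^2\prod_{j=1}^n e^{-|z_j|^2}.
\end{equation}
They fill the disk of radius \(\sqrt n\) with intensity \(1/\pi\). Their local
limit is the infinite Ginibre process \(\xi\), which is stationary. A counterpart
without boundary is the spherical ensemble \(\sigma_n\). It consists of \(n\)
points on the sphere of area \(\pi n\), with density proportional to the product
of the squared chordal distances. See \cite{HKPV} for both models.

Given a configuration and \(r>0\), join two points when their distance is at most
\(r\). We call the components of this graph \emph{\(r\)-clusters}. For a finite
configuration, the least \(r\) that makes the graph connected is the
\emph{connectivity threshold}. It equals the length of the longest edge of the
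minimal spanning tree. We ask how large this threshold is for eigenvalues, and
what the last obstruction to connectivity looks like.

\subsection{Connectivity for independent and for repelling points}

For independent points both questions have classical answers. Penrose
\cite{Penrose97} proved that, for uniform points in a square, the longest tree
edge coincides with the largest nearest-neighbour distance with probability
tending to one, and hence has a Gumbel limit. Thus the graph becomes connected
when its last isolated vertex disappears. Gupta and Kumar \cite{GK} obtained the
corresponding threshold for wireless networks. Penrose and Yang \cite{PY}
extended the coincidence and the limit law to general domains. The theory is
presented in \cite{PenroseBook}.

The Ginibre process is a standard model for points that repel, and is used for
wireless networks as well \cite{DZH}. Yogeshwaran and Adler \cite{YA} showed that
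geometric complexes built on it become topologically trivial at radii of order
\((\log n)^{1/4}\). Sharp results have been available for isolated vertices. Otto
\cite{Otto} treated the infinite process. Lopatto and Otto \cite{LO} proved that
the largest bulk nearest-neighbour distance \(M_n\) of \(\xi_n\) satisfies
\begin{equation}\label{eq:LO}
 M_n/(\log n)^{1/4}\longrightarrow\sqrt2\qquad\text{in probability},
\end{equation}
and Moreillon \cite{Moreillon} found its Gumbel fluctuations. On the sphere,
Alishahi and Zamani \cite{AZ} determined the size of the largest empty cap. These
results bound the connectivity threshold from below and fix its order. To our
knowledge, neither its leading constant nor its limit law was known.

\subsection{Isolated points and isolated islands}

The starting point of \cite{Moreillon} is that a disk of radius \(r\) is easier
to empty when an eigenvalue sits at its centre. That eigenvalue removes one
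radial mode from the hole determinant, and the hole probability gains a factor
\(e^{r^2}\). The gain is of lower order than the main cost \(e^{-r^4/4}\).

Now place \(k\) eigenvalues near the centre, so that \(k\) modes are removed. If
\(k\) is of order \(r^2\), the gain is comparable with the main cost. Indeed, the
annulus with radii \(ar\) and \(br\) is empty with probability
\(e^{-(c+o(1))r^4}\), where
\begin{equation}\label{eq:annulus}
 c=\frac{b^4-a^4}{4}-\frac{m(b^2-a^2)}{2},\qquad
 m=\frac{b^2-a^2}{2\log(b/a)};
\end{equation}
see Adhikari and Reddy \cite{AR}, and Charlier \cite{Charlier} for a full
expansion. If \(b=a+1\) and \(a>0\) is small, then \(c<1/4\). An island surrounded
by an empty collar of width \(r\) is therefore much more likely than an isolated
point. Finding the threshold requires optimizing over all shapes of the island.

\subsection{The mechanism and the contribution of this paper}

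We take two ideas from \cite{Moreillon}. The first is to normalize the extreme
value by the logarithm of a Palm quantity of the infinite process. The second is
to compare the infinite process with a finite one to \emph{relative} accuracy, by
discarding high modes; for hole probabilities such a comparison also appears in
\cite{LO}. Here the Palm quantity is the density of finite clusters. It has no
product formula, and three further steps are needed.

First, we solve the shape problem. The cost of an empty region is a multiple of
its torsional rigidity, and we prove that the collar of one particular disk is
the unique minimizer. The proof adapts the method of interior parallels of Payne
and Weinberger \cite{PW} and Hersch \cite{Hersch}, by measuring distance in both
directions from a suitably chosen level curve inside the collar.

Second, we extend the relative comparison from holes to \emph{all} events in a
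disk of radius \(R\), while keeping only \(O(R^2)\) modes.

Third, we observe that in a finite ensemble the logarithm of the probability of a
dilated event is convex in the dilation parameter, up to an explicit term. With
\(O(R^2)\) particles this term has the same order as the large-deviation cost. We
may therefore differentiate the leading-order asymptotics, and this gives the
Gumbel law.

The leading constant and the scale of the fluctuations are explicit. The
centering is an exact quantile of the infinite process, and we do not compute its
lower-order terms. For \(\xi_n\) we treat the bulk only, as do
\cite{LO,Moreillon}. For \(\sigma_n\) the results concern the whole graph.

\subsection{Organization and notation}

The results are stated below. Section~\ref{sec:input} collects the determinantal
input, and Section~\ref{sec:collar} solves the shape problem.
Section~\ref{sec:compare} proves the relative comparison and its consequences.
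Section~\ref{sec:density} estimates the density of finite clusters, and
Section~\ref{sec:proofs} proves the limit theorems. Appendix~\ref{app} contains
the numerical bounds that are used.

We write \(D_R\) for the open disk of radius \(R\) about the origin, \(|A|\) for
area, \(\#A\) for cardinality and \(d\) for distance, which is geodesic on the
sphere. The law \(\Gum\) has distribution function \(e^{-e^{-x}}\). We treat two
cases together.
\begin{itemize}
\item \emph{Ginibre case.} Fix a Borel set \(B\) with \(|B|>0\),
\(|\partial B|=0\) and \(\overline B\subset D_1\), and put \(B_n=\sqrt n\,B\). Let
\(T_{n,1}\ge T_{n,2}\ge\cdots\) be the lengths of those edges of the minimal
spanning tree of \(\xi_n\) that have an endpoint in \(B_n\). Put
\(L_n=\log(n|B|/\pi)\).
\item \emph{Spherical case.} Let \(T_{n,1}\ge T_{n,2}\ge\cdots\) be the lengths of
all edges of the minimal spanning tree of \(\sigma_n\). Put \(L_n=\log n\).
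\end{itemize}
In both cases \(T_n=T_{n,1}\), and \(T_{n,k}=0\) if there are fewer than \(k\)
such edges.

Let \(\E^0\) denote expectation under the Palm distribution of \(\xi\), and let
\(\mathcal C_r\) be the \(r\)-cluster of the point at the origin. With
\(1/\infty=0\), define
\[
 p(r)=\E^0\Bigl[\frac1{\#\mathcal C_r}\Bigr],\qquad \Psi(r)=-\log p(r).
\]
Then \(p(r)/\pi\) is the mean number of finite \(r\)-clusters per unit area, and
\(\Psi\) is nondecreasing. The contribution of \(\{\#\mathcal C_r=1\}\) to \(p(r)\)
is the reduced-Palm hole probability studied in \cite{Moreillon}.

\begin{theorem}[Gumbel law in the tail coordinate]\label{thm:main}
In both cases, \(\Psi(T_n)-L_n\Longrightarrow\Gum\).
\end{theorem}

To describe \(\Psi\), let \(\theta_*=1.8789\ldots\) be the unique positive root of
\begin{equation}\label{eq:theta}
 \sinh\theta\cosh\theta=\theta(2\cosh\theta-1).
\end{equation}
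Put \(a_*=1/(e^{2\theta_*}-1)\), and let \(m_*\) and \(c_*\) be given by
\eqref{eq:annulus} with \(a=a_*\) and \(b=a_*+1\). Numerically,
\[
 a_*=0.0238\ldots,\qquad m_*=0.1394\ldots,\qquad c_*=0.2017\ldots.
\]
For a bounded open set \(U\) and a nonempty compact set \(K\) in \(\C\), define
\begin{equation}\label{eq:I}
 \cI(U)=\frac2\pi\sup_{\psi\in C_c^\infty(U)}
 \int\bigl(2\psi-|\nabla\psi|^2\bigr),\qquad
 U_K=\{z:0<d(z,K)<1\}.
\end{equation}
Thus \(\cI(U)\) is \(2/\pi\) times the torsional rigidity of \(U\), and \(U_K\) is
the collar of \(K\). We call \(K\) \emph{linked} if \(\{z:d(z,K)\le1/2\}\) is
connected. Every finite \(1\)-cluster is linked.

\begin{theorem}[Sharp collar inequality]\label{thm:collar}
Every linked compact set \(K\) satisfies \(\cI(U_K)\ge c_*\). Equality holds if
and only if \(K\) is a closed disk of radius \(a_*\).
\end{theorem}

\begin{theorem}[Density of finite clusters]\label{thm:tail}
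As \(r\to\infty\), we have \(\Psi(r)=(c_*+o(1))r^4\). If also \(r'/r\to1\), then
\begin{equation}\label{eq:increment}
 \Psi(r')-\Psi(r)=(c_*+o(1))(r'^4-r^4)+o(1).
\end{equation}
\end{theorem}

This allows an affine normalization. Set \(r_n=\inf\{r:\Psi(r)\ge L_n\}\).

\begin{theorem}[Threshold and order statistics]\label{thm:affine}
In both cases, for fixed \(k\ge1\) and \(x\in\R\),
\begin{equation}\label{eq:order}
 \Pp\{c_*(T_{n,k}^4-r_n^4)\le x\}\longrightarrow
 e^{-e^{-x}}\sum_{j=0}^{k-1}\frac{e^{-jx}}{j!}.
\end{equation}
In particular \(4c_*r_n^3(T_n-r_n)\Longrightarrow\Gum\), and
\[
 \frac{T_n}{(\log n)^{1/4}}\longrightarrow c_*^{-1/4}=1.492\ldots
 \qquad\text{in probability}.
\]
\end{theorem}

By \eqref{eq:LO}, the ratio \(T_n/M_n\) in the Ginibre case tends to
\((4c_*)^{-1/4}=1.055\ldots\). So Penrose's coincidence fails already at leading
order. The next theorem identifies what replaces the last isolated vertex.

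\begin{theorem}[The last island]\label{thm:island}
In both cases, delete the edge of length \(T_n\) from the tree, and let \(K_n\) be
the smaller of the two resulting vertex sets. Then
\[
 \frac{\#K_n}{\sqrt{\log n}}\longrightarrow\frac{m_*}{\sqrt{c_*}}=0.310\ldots
 \qquad\text{in probability},
\]
and \(K_n\) is within Hausdorff distance \(o_{\Pp}(r_n)\) of a closed disk of
radius \(a_*r_n\). In the Ginibre case, with probability tending to one, \(T_n\)
is also the least \(r\) for which all eigenvalues in \(B_n\) lie in a single
\(r\)-cluster of \(\xi_n\).
\end{theorem}

\section{Kernels, modes, and the determinantal input}\label{sec:input}

\subsection{Radial modes}

On the sphere of area \(\pi n\) we use stereographic charts, centred at any point,
in which the metric is \(|\mathrm dz|/(1+|z|^2/n)\). Each of our processes is
determinantal, and its kernel is the projection onto the span of the orthogonal
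functions \(z^j\omega(z)^{1/2}\); see \cite[Section~4.3]{HKPV}. For \(\xi\) and
\(\xi_n\) the weight is \(\omega=\pi^{-1}e^{-|z|^2}\), with \(j\ge0\) and
\(0\le j<n\) respectively. For \(\sigma_n\) it is
\(\omega=\pi^{-1}(1+|z|^2/n)^{-n-1}\), with \(0\le j<n\). For \(R>0\) put
\[
 h_j=\int_\C|z|^{2j}\omega,\qquad
 \lambda_j=\frac1{h_j}\int_{D_R}|z|^{2j}\omega,\qquad
 w_j=\frac1{h_j(1-\lambda_j)}.
\]
For the Gaussian weight and the spherical weight, respectively,
\begin{align}
 h_j&=j!,&1-\lambda_j&=\Pp\{\Pois(R^2)\le j\},\label{eq:gaussmodes}\\
 h_j&=j!\prod_{i=1}^j\Bigl(1-\frac in\Bigr)^{-1},&
 1-\lambda_j&=\Pp\Bigl\{\operatorname{Bin}\Bigl(n,\frac{R^2}{n+R^2}\Bigr)\le j\Bigr\}.
 \label{eq:sphmodes}
\end{align}
In both cases \(h_j\ge j!\) and \(\lambda_j\le R^{2j+2}/(j+1)!\).

By \cite[Theorem~4.5.3]{HKPV}, the configuration \(X\) in \(D_R\) can be generated
in two steps. Form a random set \(S\) by including each mode \(j\) independently
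with probability \(\lambda_j\). Then sample the projection process on \(D_R\)
spanned by the selected modes. The joint density of \(S=J\) and
\(X=(z_1,\ldots,z_k)\), where \(k=\#J\), is a constant multiple of
\begin{equation}\label{eq:joint}
 \frac1{k!}\,\bigl|\det(z_i^j)_{i\le k,\,j\in J}\bigr|^2
 \prod_{j\in J}w_j\prod_{i=1}^k\omega(z_i).
\end{equation}
For \(\xi_N\) one uses \(S\cap[0,N)\) in place of the set \(S\) of \(\xi\). Take
\(R=s\sqrt n\) with \(s<1\) fixed. A Chernoff bound gives
\(\sum_{j\ge n}\lambda_j\to0\), so there is a coupling with
\begin{equation}\label{eq:couple}
 \Pp\{\xi_n\cap D_{s\sqrt n}=\xi\cap D_{s\sqrt n}\}\longrightarrow1.
\end{equation}

\subsection{Three quoted results}

We use the following facts.
\begin{itemize}
\item[(F1)] \emph{Kostlan's theorem} (\cite{Kostlan}, \cite[Section~4.7]{HKPV}).
The set \(\{|z|^2:z\in\xi\}\) has the law of \(\{\gamma_k:k\ge1\}\), where the
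\(\gamma_k\) are independent and \(\gamma_k\) has the gamma distribution with shape
\(k\) and scale one.
\item[(F2)] \emph{Negative association and domination} \cite{Goldman,Lyons}. For
disjoint bounded Borel sets \(A_i\), we have
\(\Pp\{\xi(\bigcup A_i)=0\}\le\prod\Pp\{\xi(A_i)=0\}\). If
\(0\le\sK\le\sK'\le I\) are trace-class kernels, their determinantal processes can
be coupled so that the first is contained in the second. Their total variation
distance is therefore at most \(\operatorname{Tr}(\sK'-\sK)\).
\item[(F3)] \emph{Large deviations} \cite[Section~5.4]{HP}. The empirical measure
\(\mu_N\) of \(N^{-1/2}\xi_N\) satisfies a large deviation principle in the weak
topology, with speed \(N^2\) and rate function
\[
 \mathcal J(\mu)=\int|z|^2\dd\mu-\iint\log|z-z'|\dd\mu\dd\mu-\frac34 .
\]
\end{itemize}

\subsection{Independence of distant regions}

\begin{lemma}\label{lem:decouple}
Let \(A_1,A_2,\ldots\) be at most \(n\) bounded Borel sets, of total area at most
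\(\pi n\) and at mutual distances at least \(\log n\). For \(\xi\), and also for
\(\sigma_n\), the joint law of the restrictions to these sets is within total
variation distance \(o(1)\) of the product of its marginals.
\end{lemma}

\begin{proof}
With respect to area, the kernel \(\sK\) is a projection. Its modulus at distance
\(t\) is \(\pi^{-1}e^{-t^2/2}\) in the plane and \(\pi^{-1}\cos^{n-1}(t/\sqrt n)\)
on the sphere. Both are at most \(e^{-t^2/4}\). Let \(H\) be the
\(\frac12\log n\)-neighbourhood of \(A_i\). Since \(\sK=\sK^2\), for \(j\ne i\),
\[
 \|\one_{A_i}\sK\one_{A_j}\|_1
 \le\|\one_{A_i}\sK\|_2\|\one_H\sK\one_{A_j}\|_2
 +\|\one_{A_i}\sK\one_{H^c}\|_2\|\sK\one_{A_j}\|_2
 \le Cne^{-(\log n)^2/16}.
\]
Let \(\sK_1\) be the compression of \(\sK\) to \(\bigcup A_i\), and let
\(\sK_2=\sum_i\one_{A_i}\sK\one_{A_i}\). These kernels define the joint law and the
product law. The quantity \(\eta=\|\sK_1-\sK_2\|_1\) decays faster than any power
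of \(n\). The kernel
\[
 \sK_3=\frac{\sK_1+(\sK_2-\sK_1)_+}{1+\eta}
\]
lies between \(0\) and \(I\), and dominates both \(\sK_1/(1+\eta)\) and
\(\sK_2/(1+\eta)\). Apply (F2) to consecutive terms of the list
\(\sK_1,\ \sK_1/(1+\eta),\ \sK_3,\ \sK_2/(1+\eta),\ \sK_2\). The total variation
distance is at most \(Cn\eta\).
\end{proof}

\section{The sharp collar inequality}\label{sec:collar}

In this section \(a=a_*\), \(b=a+1\) and \(m=m_*\). The supremum in \eqref{eq:I}
may be taken over \(H_0^1(U)\). It is then attained only by the \emph{torsion
function}, which solves \(-\Delta\psi=1\) in \(U\) and is smooth and positive
there.

\subsection{The optimal annulus}

The torsion function of the annulus \(a<|z|<b\) is, with \(\rho=|z|\),
\[
 u(\rho)=\frac{b^2-\rho^2}4-\frac m2\log\frac b\rho,\qquad
 u'(\rho)=\frac{m-\rho^2}{2\rho}.
\]
Integration by parts shows that \(\cI\) of the annulus is
\(\frac2\pi\int u=c_*\). For \(0\le t\le1\) set
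\[
 f(t)=u(a+t),\qquad g=2f-f'^2,\qquad G(t)=\int_0^tg.
\]

\begin{lemma}\label{lem:profile}
We have \(G(1)=0\) and \(2\pi\int_0^1tg(t)\dd t=\frac\pi2c_*\). There is
\(t_0\in(1/2,1/\sqrt2)\) such that \(G<0\) on \((0,t_0)\) and \(G>0\) on
\((t_0,1)\). Moreover \(f'(t_0)\ne0\).
\end{lemma}

\begin{proof}
Put \(H(\rho)=\rho u'^2+2\rho u\). The equation \(\rho u''+u'=-\rho\) gives
\(H'=2u-u'^2\), so \(G(t)=H(a+t)-H(a)\). Since \(a^2<m<b^2\), the identity
\(H(a)=H(b)\) is equivalent to \((m-a^2)\sqrt b=(b^2-m)\sqrt a\), that is, to
\[
 m=\sqrt{ab}\,\bigl(a+b-\sqrt{ab}\bigr).
\]
We have \(b/a=e^{2\theta_*}\), whence \(\sqrt{ab}=1/(2\sinh\theta_*)\),
\(a+b=\coth\theta_*\) and \(m=\coth\theta_*/(4\theta_*)\). The last display is
therefore \eqref{eq:theta}, and \(G(1)=0\). It follows that
\(2\pi\int tg=2\pi\int(a+t)g=\frac\pi2c_*\).

Next, \(g'=2f'(1-f'')\) and \(f''<0\). So \(g\) first increases strictly and then
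decreases strictly. It is negative at both endpoints and has integral zero. Hence
\(G\) has exactly one zero \(t_0\) in \((0,1)\), with the stated signs.
Appendix~\ref{app} shows that \(H(0.6)<H(b)<H(0.72)\), and thus
\(0.6<a+t_0<0.72\). This gives \(0.57<t_0<0.70\). It also gives \((a+t_0)^2>m\), so
that \(f'(t_0)<0\).
\end{proof}

\subsection{Parallel sets}

The following lemma is due to Sz.-Nagy \cite{SzNagy}. We recall the argument, in
the form used by Fradelizi and Marsiglietti \cite[Section~3.2]{FM}.

\begin{lemma}\label{lem:nagy}
\textup{(a)} If \(M\subset\C\) is compact and connected, then
\(|\{z:d(z,M)\le s\}|-\pi s^2\) is concave in \(s>0\).

\textup{(b)} Let \(\Omega\) be a bounded open set with connected complement that
contains an open disk of radius \(s_0\). Then
\(|\{z\in\Omega:d(z,\Omega^c)\le s\}|+\pi s^2\) is concave in \(s\in(0,s_0)\).
\end{lemma}

\begin{proof}
For a finite set \(Z\), let \(Z_s\) be the union of the closed disks of radius
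\(s\) about its points, and let \(V(s)=|Z_s|\). The derivative \(V'\) is the
perimeter of \(Z_s\) and is continuous. For all but finitely many \(s\), the
boundary of \(Z_s\) consists of arcs of total angle \(\Theta\), meeting at reentrant
corners where the normal turns by angles \(\vartheta_i\in(0,\pi)\). By the
Gauss--Bonnet formula,
\[
 V''(s)=\Theta-\sum_i2\tan(\vartheta_i/2)\le\Theta-\sum_i\vartheta_i
 =2\pi\chi(Z_s),
\]
where \(\chi\) is the Euler characteristic.

For (a), let \(Z\subset M\) be \(\varepsilon\)-dense in \(M\). For \(s>\varepsilon\)
the set \(Z_s\) is connected, so \(V''\le2\pi\). Let \(\varepsilon\to0\); concavity
passes to the pointwise limit.

For (b), take \(M=\overline{D_R}\setminus\Omega\) with \(R\) large. This set is
connected. For \(\varepsilon<s<s_0\) the set \(Z_s\) is connected and has a hole, so
\(V''\le0\). In the limit,
\(\pi(R+s)^2-|\Omega|+|\{z\in\Omega:d(z,\Omega^c)\le s\}|\) is concave on
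\((0,s_0)\), which is the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:collar}}

\emph{Step 1: a test function.} Let \(K\) be linked. Let \(W\) be the unbounded
component of \(\{z:d(z,K)>t_0\}\), and put \(M=\C\setminus W\). Since \(t_0>1/2\),
the set \(\{d(\cdot,K)\le t_0\}\) is connected, and hence so is \(M\). The open set
\(\Omega=\C\setminus\overline W\) has connected complement and contains an open
disk of radius \(t_0\). The boundary \(\partial W\) lies in the null set
\(\{d(\cdot,K)=t_0\}\). Extend \(f\) by zero outside \([0,1]\), and define
\[
 \tau(z)=t_0+d(z,M)-d(z,W),\qquad \phi=f\circ\tau .
\]
Both functions are Lipschitz, and \(|\nabla\tau|=1\) almost everywhere.

We claim that \(\phi=0\) outside \(U_K\). There are three cases.
\begin{itemize}
\item If \(z\in K\), then \(d(z,W)\ge t_0\), so \(\tau(z)\le0\).
\item If \(z\in W\) and \(d(z,K)\ge1\), then \(d(z,M)=d(z,\partial W)\ge1-t_0\), so
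\(\tau(z)\ge1\).
\item Let \(z\in M\) with \(d(z,K)\ge1\), and let \(z'\in W\). The segment
\([z,z']\) passes within distance \(t_0\) of some \(y\in K\), since otherwise
\(z\in W\). Both endpoints are farther than \(t_0\) from \(y\). So the point of the
segment closest to \(y\) is interior, and Pythagoras' theorem gives
\(|z-z'|\ge(1-t_0^2)^{1/2}>t_0\). Hence \(\tau(z)\le0\).
\end{itemize}
Thus \(\phi\in H_0^1(U_K)\).

\emph{Step 2: the inequality.} By Lemma~\ref{lem:nagy}, the image of Lebesgue
measure under \(\tau\) has a density on \((0,1)\). Write it as \(2\pi t+P(t)\). Then
\(P\) is integrable and \(P\ge-2\pi\). Part (b) shows that \(P\) is nondecreasing on
\((0,t_0)\), and part (a) that it is nonincreasing on \((t_0,1)\). By
Lemma~\ref{lem:profile},
\[
 \int\bigl(2\phi-|\nabla\phi|^2\bigr)
 =\int_0^1g(t)\bigl(2\pi t+P(t)\bigr)\dd t
 =\frac\pi2c_*+\int_0^1g(t)\bigl(P(t)+2\pi\bigr)\dd t .
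\]
For \(y>0\), the set \(\{P+2\pi>y\}\) is, up to finitely many points, an interval
\((t_-,t_+)\) with \(t_-\le t_0\le t_+\). The integral of \(g\) over this interval
is \(G(t_+)-G(t_-)\ge0\). Integrating in \(y\) shows that the last term above is
nonnegative. Therefore \(\cI(U_K)\ge c_*\).

\emph{Step 3: equality.} A closed disk of radius \(a\) gives equality. Conversely,
suppose that \(\cI(U_K)=c_*\). Then \(\phi\) is the torsion function of \(U_K\). The
set \(\partial W=\{\tau=t_0\}\) lies in \(U_K\), and \(f'(t_0)\ne0\). So \(\tau\) is
smooth near \(\partial W\), and there
\[
 f''(\tau)+f'(\tau)\Delta\tau=-1=f''(\tau)+\frac{f'(\tau)}{a+\tau}.
\]
Hence \(\Delta\tau=1/(a+\tau)\). As \(|\nabla\tau|=1\), the compact smooth curve
\(\partial W\) has constant curvature \(1/(a+t_0)\). It is a disjoint union of
circles of radius \(a+t_0\), and \(M\) is the union of the disks that they bound.
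Since \(M\) is connected there is one circle, say with centre \(z_0\). Then
\(\tau(z)=|z-z_0|-a\), and \(U_K=\{\phi>0\}\) is the annulus \(a<|z-z_0|<b\).

By Step~1, \(K\) lies in the disk \(|z-z_0|\le a\). Each point of this disk is at
distance less than \(1\) from \(K\) and is not in \(U_K\), so it belongs to \(K\).
\qed

\begin{corollary}\label{cor:two}
Let \(K,K'\) be compact sets of diameter at most \(1\) with \(d(K,K')\ge1\). Then
\(\cI(U_{K\cup K'})>c_*\).
\end{corollary}

\begin{proof}
Both sets are linked, and \(U_{K\cup K'}=U_K\cup U_{K'}\). Since \(\cI\) is
monotone, we may assume that both are disks of radius \(a\). If
\(\cI(U_K\cup U_{K'})=c_*\), then the torsion function of \(U_K\), extended by zero,
is the torsion function of the union. But it vanishes on the nonempty open set
\(U_{K'}\setminus\overline{U_K}\), a contradiction.
\end{proof}

\section{Relative comparison of finite and infinite ensembles}\label{sec:compare}

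\subsection{Discarding high modes}

The probability that a mode above \(\Lambda R^2\) is selected in \(D_R\) is
exponentially small in \(R^2\). The events we study are far rarer than that. We
therefore need a bound that holds conditionally on the configuration.

\begin{lemma}\label{lem:modes}
For every \(\alpha\ge1\) there is \(\Lambda\ge1\) with the following property. For
all large \(R\), all \(N\ge\Lambda R^2\) and every event \(\mathcal E\) determined by
the configuration \(X\) in \(D_R\),
\[
 \Pp\bigl(\mathcal E\cap\{S\not\subset[0,N)\}\bigr)
 \le e^{-R^2}\Pp(\mathcal E)+e^{-\alpha R^4}.
\]
This holds for \(\xi\), and for \(\sigma_n\) whenever \(n\ge R^6\).
\end{lemma}

\begin{proof}
For \(j\ge9e^2R^2\) we have
\begin{equation}\label{eq:largej}
 (9R^2)^j/j!\le e^{-j},\qquad\lambda_j\le e^{-j-1},\qquad w_j\le2/j!.
\end{equation}
Let \(j_0=\lceil\max(9e^2,\sqrt\alpha)R^2\rceil\). If \(\#S\ge2j_0\), then \(S\) has
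at least \(j_0\) elements in \([j_0,\infty)\). This has probability at most
\((\sum_{j\ge j_0}\lambda_j)^{j_0}\le e^{-j_0^2}\le e^{-\alpha R^4}\). So it is
enough to consider \(X=(z_1,\ldots,z_k)\) with \(1\le k\le C_1R^2\), where
\(C_1\ge1\) depends only on \(\alpha\).

Put \(v_j=\sqrt{w_j}\,(z_i^j)_{i\le k}\in\C^k\) and \(\Sigma=\sum_jv_jv_j^*\). By
\eqref{eq:joint} and the Cauchy--Binet formula,
\[
 \Pp\{j\in S\mid X\}=1-\frac{\det(\Sigma-v_jv_j^*)}{\det\Sigma}
 =v_j^*\Sigma^{-1}v_j .
\]
The matrix \(V\) with columns \(v_0,\ldots,v_{k-1}\) is invertible, and
\(\Sigma\ge VV^*\). Let \(\beta(z)=\sum_{l<k}\beta_lz^l\) be the polynomial that
agrees with \(z^j\) at \(z_1,\ldots,z_k\). Then
\begin{equation}\label{eq:leverage}
 \Pp\{j\in S\mid X\}\le|V^{-1}v_j|^2=\sum_{l<k}|\beta_l|^2\frac{w_j}{w_l}.
\end{equation}
Hermite's interpolation formula gives, for \(|z|=R\),
\[
 \beta(z)=\frac1{2\pi i}\oint_{|\zeta|=3R}\frac{\zeta^j}{\zeta-z}
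 \Bigl(1-\prod_{s=1}^k\frac{z-z_s}{\zeta-z_s}\Bigr)\dd\zeta .
\]
Every factor of the product has modulus at most one, so \(|\beta(z)|\le3(3R)^j\).
By Parseval's identity, \(\sum_l|\beta_l|^2R^{2l}\le9(9R^2)^j\). For \(l<k\) and
large \(R\), formulas \eqref{eq:gaussmodes} and \eqref{eq:sphmodes} give
\[
 1/w_l\le h_l\le2\,l!\le2(C_1R^2)^l .
\]
Inserting these bounds and \eqref{eq:largej} into \eqref{eq:leverage}, we obtain
\[
 \Pp\{j\in S\mid X\}\le36\,C_1^{\,C_1R^2}e^{-j}\qquad(j\ge9e^2R^2).
\]
Take \(\Lambda=9e^2+C_1\log C_1+2\). For large \(R\), the sum over
\(j\ge\Lambda R^2\) is at most \(e^{-R^2}\).
\end{proof}

\begin{proposition}[Relative comparison]\label{prop:compare}
The following hold as \(R\to\infty\), uniformly over events \(\mathcal E\)
determined by the configuration in \(D_R\).

\textup{(a)} With \(\alpha,\Lambda\) as in Lemma~\ref{lem:modes} and
\(N\ge\Lambda R^2\),
\[
 \Pp\{\xi_N\in\mathcal E\}=(1+o(1))\Pp\{\xi\in\mathcal E\}+O(e^{-\alpha R^4}).
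\]

\textup{(b)} If \(R\le(\log n)^3\), then in any stereographic chart
\[
 \Pp\{\sigma_n\in\mathcal E\}=(1+o(1))\Pp\{\xi\in\mathcal E\}+O(e^{-R^4}).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:modes}, conditioning \(\xi\) or \(\sigma_n\) on
\(S\subset[0,N)\) changes the probability of \(\mathcal E\) only by errors of the
stated form. The modes are selected independently, so the conditioned \(\xi\) has
the law of \(\xi_N\) in \(D_R\). This proves (a).

For (b) take \(\alpha=1\) and \(N=\lceil\Lambda R^2\rceil\). Compare
\eqref{eq:gaussmodes} with \eqref{eq:sphmodes} term by term. For \(j<N\), the two
versions of \(w_j\) have ratio \(1+O(N^2/n)\). The same is true of the two weights
\(\omega\) on \(D_R\). On \(\{S\subset[0,N)\}\), the expression \eqref{eq:joint}
contains at most \(2N\) such factors. So the two conditioned laws have density
ratio \(1+O(N^3/n)=1+o(1)\).
\end{proof}

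\subsection{Linear statistics}

For a real Lipschitz function \(\psi\) with compact support, put
\[
 Y_r(\psi)=r^{-2}\sum_{z\in\xi}\psi(z/r)-\frac1\pi\int\psi .
\]

\begin{lemma}\label{lem:linear}
For \(\psi\ne0\) and \(t>0\),
\[
 \limsup_{r\to\infty}r^{-4}\log\Pp\{|Y_r(\psi)|\ge t\}
 \le-\frac{2\pi t^2}{\int|\nabla\psi|^2}.
\]
In particular,
\begin{equation}\label{eq:hole}
 \limsup_{r\to\infty}r^{-4}\log\Pp\{\xi(r\supp\psi)=0\}
 \le-\frac2\pi\int\bigl(2\psi-|\nabla\psi|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let \(\supp\psi\subset D_\rho\) with \(\rho\ge1\), and let \(R=\rho r\). Choose
\(\alpha\ge1\) larger than the claimed exponent. By
Proposition~\ref{prop:compare}(a) we may replace \(\xi\) by \(\xi_N\), where
\(N=\lceil\Lambda R^2\rceil\). Put \(\kappa=\Lambda\rho^2=\lim N/r^2\) and
\(\tilde\psi(z)=\psi(\sqrt\kappa\,z)\). Let \(\mu_0\) be the uniform probability
measure on \(D_1\). Then
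\(Y_r(\psi)=\kappa\int\tilde\psi\dd(\mu_N-\mu_0)+o(1)\), uniformly over
configurations.

Write \(\mathcal W(\nu)=-\iint\log|z-z'|\dd\nu\dd\nu\). The function
\(|z|^2-1-2\int\log|z-z'|\dd\mu_0(z')\) vanishes on \(D_1\) and is nonnegative
elsewhere. Hence, whenever \(\mathcal J(\mu)<\infty\),
\[
 \mathcal J(\mu)\ge\mathcal W(\mu-\mu_0)
 \ge\frac{2\pi\bigl(\int\tilde\psi\dd(\mu-\mu_0)\bigr)^2}{\int|\nabla\tilde\psi|^2}.
\]
For smooth \(\tilde\psi\), the second inequality is the Cauchy--Schwarz inequality
for \(\mathcal W\), applied to \(\mu-\mu_0\) and \(-\Delta\tilde\psi/(2\pi)\). The
Lipschitz case follows by mollification. The Dirichlet integral is invariant under
dilation and \(N^2\sim\kappa^2r^4\), so (F3) gives the first assertion.

If \(r\supp\psi\) is empty, then \(Y_r(\psi)=-\frac1\pi\int\psi\). Since
\((\int\psi)^2/\int|\nabla\psi|^2\ge\int(2\psi-|\nabla\psi|^2)\), we obtain
\eqref{eq:hole}.
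\end{proof}

\subsection{Convexity under dilation}

The next lemma uses the familiar principle from statistical mechanics that a
convergent sequence of convex functions may be differentiated.

\begin{lemma}\label{lem:dilation}
Let \(\mathcal A\) be an event determined by the configuration in \(D_3\), and put
\(F(r)=-\log\Pp\{r^{-1}\xi\in\mathcal A\}\). Suppose that \(F(r)\sim cr^4\) with
\(0<c<\infty\). If \(r\to\infty\) and \(r'/r\to1\), then
\[
 F(r')-F(r)=(c+o(1))(r'^4-r^4)+o(1).
\]
\end{lemma}

\begin{proof}
Take \(R^2=18r^2\), \(\alpha=\max(1,c)\) and \(N=\lceil\Lambda R^2\rceil\). For
\(s\in[1/2,2]\) define
\[
 F_N(s)=-\log\Pp\{(r\sqrt s)^{-1}\xi_N\in\mathcal A\}.
\]
These events are determined by the configuration in \(D_R\). The corresponding
probabilities for \(\xi\) are at least \(e^{-5cr^4}\), which is much larger than
\(e^{-\alpha R^4}\). By Proposition~\ref{prop:compare}(a), uniformly in \(s\),
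\begin{equation}\label{eq:FN}
 F_N(s)=F(r\sqrt s)+o(1).
\end{equation}
A change of variables in \eqref{eq:jpdf} shows that, up to a constant independent
of \(s\),
\[
 -F_N(s)-\frac{N(N+1)}2\log s
 =\log\int_{\{z_1,\ldots,z_N\}\in\mathcal A}
 \prod_{i<j}|z_i-z_j|^2\,e^{-sr^2\sum_j|z_j|^2}\prod_j\dd^2z_j .
\]
The right side is smooth and, by H\"older's inequality, convex in \(s\). By
\eqref{eq:FN}, the left side divided by \(r^4\) converges pointwise to
\(-cs^2-\frac12(18\Lambda)^2\log s\). This limit is continuously differentiable, so
the derivatives converge locally uniformly on \((1/2,2)\). Hence
\(r^{-4}F_N'(s)\to2cs\) locally uniformly. Integrate from \(1\) to \((r'/r)^2\) and
use \eqref{eq:FN} again.
\end{proof}

\section{The density of finite clusters}\label{sec:density}

An \emph{\(r\)-island} is an \(r\)-cluster of diameter at most \(r\). The
\emph{anchor} of a finite cluster is its leftmost point, with ties broken by
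height. For \(0<\varepsilon<1/10\), a finite \(r\)-cluster \(\mathcal C\) is
\emph{\(\varepsilon\)-typical} if
\[
 |r^{-2}\#\mathcal C-m_*|\le\varepsilon
\]
and \(r^{-1}\mathcal C\) is within Hausdorff distance \(\varepsilon\) of a closed
disk of radius \(a_*\). A typical cluster has diameter less than \(r/2\), so it is
an island. Let \(\square_r=[0,r/3)^2\). Any two points of \(\square_r\) are joined,
so at most one cluster is anchored there.

\subsection{Clusters of bounded diameter}

If \(\mathcal C\) is a union of finitely many finite \(r\)-clusters of \(\xi\) and
\(K=r^{-1}\mathcal C\), then \(rU_K\) contains no point of \(\xi\). The following
lemma reduces all such possibilities to finitely many hole events.

\begin{lemma}\label{lem:compact}
Let \(\mathcal K\) be a family of nonempty compact sets that is compact in the
Hausdorff metric. Then \(\cI(U_K)\) attains its minimum on \(\mathcal K\). For every
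\(c\) below this minimum, there are finitely many compact sets
\(E_i\subset\bigcup_{K\in\mathcal K}U_K\) such that each \(U_K\) contains some
\(E_i\), and \(\Pp\{\xi(rE_i)=0\}\le e^{-cr^4}\) for all \(i\) and all large \(r\).
\end{lemma}

\begin{proof}
For \(\psi\in C_c^\infty(\C)\), the set \(\{K:\supp\psi\subset U_K\}\) is open in the
Hausdorff metric. So \(K\mapsto\cI(U_K)\) is lower semicontinuous and attains its
minimum. For each \(K\in\mathcal K\) choose \(\psi\in C_c^\infty(U_K)\) with
\(\frac2\pi\int(2\psi-|\nabla\psi|^2)>c\). Finitely many of the corresponding open
sets cover \(\mathcal K\). Let the \(E_i\) be the supports of these functions, and
apply \eqref{eq:hole}.
\end{proof}

\begin{proposition}\label{prop:cell}
As \(r\to\infty\),
\begin{equation}\label{eq:oneisland}
 \Pp\{\text{an \(r\)-island of \(\xi\) is anchored in }\square_r\}
 =e^{-(c_*+o(1))r^4}.
\end{equation}
Fix \(C_0\ge1\) and \(\varepsilon\in(0,1/10)\). There is \(\delta\in(0,1/2)\) such
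that, for all large \(r\) and all \(z\in\C\), each of the following events has
probability at most \(e^{-(c_*+\delta)r^4}\):
\begin{itemize}
\item[\textup{(i)}] some \(r\)-cluster of diameter at most \(C_0r\), anchored in
\(\square_r\), is not \(\varepsilon\)-typical;
\item[\textup{(ii)}] two distinct \(r\)-islands are anchored in \(\square_r\) and in
\(z+\square_r\).
\end{itemize}
\end{proposition}

\begin{proof}
The linked compact subsets of a fixed closed disk form a compact family, because a
Hausdorff limit of connected compact sets is connected. So the upper bound in
\eqref{eq:oneisland} follows from Theorem~\ref{thm:collar} and
Lemma~\ref{lem:compact}.

\emph{The lower bound.} Write \(a=a_*\), \(b=a+1\), \(m=m_*\) and \(y=r^2\). By
stationarity we may apply (F1) about the centre of \(\square_r\). Consider the event
that \(\gamma_k\le a^2y\) for all \(k\le my\) and \(\gamma_k>b^2y\) for all
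\(k>my\). On this event the inner points form an island contained in
\(\square_r\). Its probability is a product over \(k\).

The factors with \(k\le a^2y\) or \(k>b^2y+1\) are at least \(1/2\). Since also
\(\sum_k\Pp\{\gamma_k\le b^2y\}=b^2y\), their product is at least \(e^{-O(y)}\). The
remaining factors are at least \(\Pp\{\Pois(a^2y)=k\}\) for \(k\le my\), and at
least \(\Pp\{\Pois(b^2y)=k-1\}\) for \(k>my\). By Stirling's formula, the
probability is at least \(\exp(-cy^2-O(y\log y))\), where
\begin{align*}
 c&=\int_{a^2}^m\Bigl(t\log\frac t{a^2}-t+a^2\Bigr)\dd t
 +\int_m^{b^2}\Bigl(t\log\frac t{b^2}-t+b^2\Bigr)\dd t\\
 &=\frac{b^4-a^4}4+m^2\log\frac ba-m(b^2-a^2)=c_* .
\end{align*}

\emph{Event \textup{(i)}.} Let \(\varepsilon_1\in(0,\varepsilon)\) be small, and let
\(K\) be the cluster rescaled by \(1/r\). The linked subsets of
\(\overline{D_{C_0+1}}\) at Hausdorff distance at least \(\varepsilon_1\) from every
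closed disk of radius \(a\) form a compact family. By Theorem~\ref{thm:collar} and
Lemma~\ref{lem:compact}, the probability that \(K\) belongs to this family decays
with an exponent larger than \(c_*\).

Otherwise \(K\) is within distance \(2\varepsilon_1\) of a disk of radius \(a\)
whose centre \(z_0\) belongs to a fixed finite set. Put \(a'=a+2\varepsilon_1\),
\(b'=b-2\varepsilon_1\) and \(\vartheta=\log(b'/a')\). The annulus
\(a'<|z-z_0|<b'\) contains no point of \(r^{-1}\xi\), and the points that it
encloses are exactly those of \(K\). Let \(v\) be the torsion function of this
annulus, extended by zero. Let \(\chi\) be the continuous function that equals
\(1\) on the inner disk, is harmonic in the annulus and vanishes outside. Then
\[
 \int\nabla v\cdot\nabla\chi=0,\qquad\int|\nabla\chi|^2=\frac{2\pi}\vartheta,\qquad
 \frac1\pi\int\chi=m':=\frac{b'^2-a'^2}{2\vartheta}.
\]
On our event \(Y_r(v)=-\frac1\pi\int v\) and \(Y_r(\chi)=r^{-2}\#K-m'\). If the
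cluster is not typical and \(\varepsilon_1\) is small, then
\(|Y_r(\chi)|\ge\varepsilon/2\). So one of the two functions
\(\psi=v\pm\frac14\varepsilon\vartheta\chi\) satisfies
\[
 |Y_r(\psi)|\ge\frac1\pi\int v+\frac{\varepsilon^2\vartheta}8
 =\frac1\pi\int|\nabla\psi|^2 .
\]
By Lemma~\ref{lem:linear}, the probability of this decays with exponent at least
\(\frac2\pi\int v+\varepsilon^2\vartheta/4\). As \(\varepsilon_1\to0\) this tends to
\(c_*+\frac14\varepsilon^2\log(b/a)\). It therefore exceeds \(c_*\) for small
\(\varepsilon_1\).

\emph{Event \textup{(ii)}.} For \(|z|\le10r\), apply Corollary~\ref{cor:two} and
Lemma~\ref{lem:compact} to the compact family of unions
\(K\cup K'\subset\overline{D_{12}}\) with \(K,K'\) as in the corollary. For
\(|z|>10r\), apply Lemma~\ref{lem:compact} with \(c=3c_*/4\) to the linked subsets
of \(\overline{D_2}\). The resulting sets \(E_i\) lie in \(D_3\). The event forces
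two disjoint sets \(rE_i\) and \(z+rE_j\) to be empty. By (F2), its probability is
at most \(Ce^{-3c_*r^4/2}\).
\end{proof}

\subsection{Clusters of large diameter}\label{sec:blocks}

We use a standard block argument; compare \cite{PenroseBook}. Tile the plane by
closed squares of side \(r/3\), called \emph{cells}. A cell is \emph{empty} if its
interior contains no point, and \emph{occupied} otherwise. By \eqref{eq:hole}, a
cell is empty for \(\xi\) with probability at most \(e^{-c_0r^4}\), for some
\(c_0>0\) and all large \(r\). Fix an integer \(k_0\ge3\) with \(c_0k_0>2\), and from
now on set \(C_0=2k_0\).

Group the cells into \(k_0\times k_0\) \emph{blocks}. For a block \(Q\), let \(Q^+\)
be the union of \(Q\) and the eight blocks around it. Call \(Q\) \emph{good} if
\(Q^+\) contains no path of \(k_0\) distinct empty cells in which consecutive cells
share a side. By (F2), for large \(r\),
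\begin{equation}\label{eq:good}
 \Pp\{Q\text{ is not good}\}\le9k_0^2\,4^{k_0}e^{-c_0k_0r^4}\le e^{-r^4}.
\end{equation}

\begin{lemma}\label{lem:mainland}
In any locally finite configuration, each good block \(Q\) determines an
\(r\)-cluster \(\cM_Q\) with points in the first and last columns of cells of
\(Q^+\). Every other \(r\)-cluster that meets \(Q\) is contained in \(Q^+\), and so
has diameter at most \(C_0r\). If two good blocks \(Q,Q'\) share a side, then
\(\cM_Q=\cM_{Q'}\).
\end{lemma}

\begin{proof}
The ring around \(Q\) is the union of four rectangles of \(3\times1\) blocks. None
of them is crossed the short way by a path of empty cells. By the duality for site
percolation on the square lattice, each is crossed the long way by a path of
occupied cells in which consecutive cells share a side or a corner. Let
\(\Gamma_Q\) be the union of the cells of these four paths. It is connected, it
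meets all eight blocks of the ring, and it meets every curve from \(Q\) to
\(\partial Q^+\). Points in touching cells are at distance at most
\(2\sqrt2\,r/3<r\). So all points in \(\Gamma_Q\) belong to one cluster \(\cM_Q\).

Suppose that a cluster meets \(Q\) and leaves \(Q^+\). One of its edges, drawn as a
segment, meets a cell of \(\Gamma_Q\). An endpoint of this edge is within
\(r/2+\sqrt2\,r/3<r\) of a point in that cell. So the cluster is \(\cM_Q\).

Finally, \(\Gamma_Q\) runs from \(Q'\) to the block on the opposite side of \(Q\),
which lies outside the interior of \(Q'^+\). Hence \(\Gamma_Q\) meets
\(\Gamma_{Q'}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Let \(p_0(r)/\pi\) be the intensity of the anchors of \(r\)-islands of \(\xi\). By
the mass transport principle, \(p(r)/\pi\) is the intensity of the anchors of all
finite \(r\)-clusters. At most one anchor lies in \(\square_r\). So
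\(r^2p_0(r)/(9\pi)\) and \(r^2p(r)/(9\pi)\) are the probabilities that an island,
respectively a finite cluster, is anchored there.

Let \(Q\) be the block containing \(\square_r\). If \(Q\) is good, then \(\cM_Q\) has
points to the left of \(Q\) and is not anchored in \(\square_r\). Any cluster
anchored there then has diameter at most \(C_0r\). By \eqref{eq:good} and
Proposition~\ref{prop:cell},
\begin{equation}\label{eq:pp0}
 p(r)=(1+o(1))\,p_0(r)=e^{-(c_*+o(1))r^4}.
\end{equation}
Let \(\mathcal A\) be the event that a \(1\)-island is anchored in \(\square_1\). It
is determined by the configuration in \(D_3\), and
\(\Pp\{r^{-1}\xi\in\mathcal A\}=r^2p_0(r)/(9\pi)\). Now \eqref{eq:increment} follows
from Lemma~\ref{lem:dilation} and \eqref{eq:pp0}.
\end{proof}

\section{Proofs of the extreme-value theorems}\label{sec:proofs}

\subsection{The good event}

Theorem~\ref{thm:tail} gives \(r_n^4\sim(\log n)/c_*\). Since
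\(\Psi(r_n-r_n^{-4})<L_n\le\Psi(r_n+r_n^{-4})\), it also gives
\(\Psi(r_n)=L_n+o(1)\). Fix \(x\in\R\) and \(\varepsilon\in(0,1/10)\), and put
\[
 r=(r_n^4+x/c_*)^{1/4},\qquad\ell=\log n .
\]
By \eqref{eq:increment} and \eqref{eq:pp0},
\begin{equation}\label{eq:mean}
 e^{L_n}p_0(r)\longrightarrow e^{-x},\qquad
 e^{-(c_*+\delta)r^4}\le n^{-1-\delta}\quad\text{for large }n.
\end{equation}
Unless stated otherwise, clusters and islands refer to this radius \(r\).

For an open disk \(D\) of radius at least \(\ell\), let \(\mathcal G(D)\) be the
event that
\begin{itemize}
\item every block meeting \(D\) is good;
\item every cluster of diameter at most \(C_0r\) that meets \(D\) is
\(\varepsilon\)-typical;
\item distinct islands that meet \(D\) are at distance more than \(\ell\).
\end{itemize}
This event is determined by the configuration within distance \(3C_0r\) of \(D\).
By \eqref{eq:good}, Proposition~\ref{prop:cell} and a union bound over cells and
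pairs of cells,
\begin{equation}\label{eq:G}
 \Pp\{\xi\notin\mathcal G(D)\}\le C|D|\ell^2n^{-1-\delta}.
\end{equation}
On \(\mathcal G(D)\), Lemma~\ref{lem:mainland} provides one cluster \(\cM\), the
\emph{mainland}, that comes within distance \(C_0r\) of every point of \(D\). All
other clusters meeting \(D\) are typical islands.

\begin{proposition}\label{prop:poisson}
In both cases, the number of edges with \(T_{n,k}>r\) converges in distribution to
\(\Pois(e^{-x})\). With probability tending to one, each of these edges is the only
tree edge leaving some \(\varepsilon\)-typical island.
\end{proposition}

On the sphere, typicality is understood in a chart centred near the island. In
both cases we use the following elementary criterion. If \(N_i\) are independent
nonnegative integer variables with
\begin{equation}\label{eq:criterion}
 \sum_i\E N_i\to e^{-x},\qquad\max_i\E N_i\to0,\qquad
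 \sum_i\E N_i(N_i-1)\to0,
\end{equation}
then \(\sum_iN_i\Longrightarrow\Pois(e^{-x})\). In both ensembles the pairwise
distances are almost surely distinct, so the tree is unique.

\subsection{The Ginibre case}

Choose \(s<s'<1\) with \(\overline B\subset D_s\), and let \(D=D_{s\sqrt n}\). Since
\(|\partial B|=0\), the \(\ell\)-neighbourhood of \(\partial B_n\) has area \(o(n)\).
By \eqref{eq:couple}, \eqref{eq:mean} and \eqref{eq:G}, the following hold with
probability tending to one: \(\xi_n\) and \(\xi\) agree in \(D_{s'\sqrt n}\), both
belong to \(\mathcal G(D)\), and no island is anchored within \(\ell\) of
\(\partial B_n\). We work on this event.

Let \(e\) be a tree edge longer than \(r\) with an endpoint \(z\in B_n\). The open
disk with diameter \(e\) contains no eigenvalue, since otherwise \(e\) would be the
longest side of a triangle. If \(e\) were longer than \(4C_0r\), this disk would
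contain a disk of radius \(2C_0r\) with \(z\) on its boundary. Its centre would lie
in \(D\) and be farther than \(C_0r\) from \(\cM\), which is impossible. So \(e\) has
length at most \(4C_0r<\ell\).

A tree edge is never the longest edge of a cycle, so the endpoints of \(e\) lie in
different clusters. They cannot both lie in islands, which are more than \(\ell\)
apart. Hence \(e\) joins \(\cM\) to an island, and for the same reason about cycles
it is the shortest edge between them. This island is within \(4C_0r\) of \(B_n\),
so it is contained in \(B_n\).

Conversely, the shortest edge leaving an island anchored in \(B_n\) belongs to the
tree, is longer than \(r\) and has an endpoint in \(B_n\). The edges with
\(T_{n,k}>r\) therefore correspond bijectively to the islands of \(\xi\) anchored in
\(B_n\), and each of these islands is left by exactly one tree edge.

It remains to count the islands. As \(|\partial B|=0\), we can choose squares
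\(A_i\subset B_n\) of side \(\ell^2\), at mutual distances at least \(2\ell\), that
cover all of \(B_n\) except for area \(o(n)\). By \eqref{eq:mean}, with probability
tending to one no island is anchored in the remainder. Let \(N_i\) be the number of
islands of \(\xi\) anchored in \(A_i\). Then \(\E N_i=\ell^4p_0(r)/\pi\), and
Proposition~\ref{prop:cell}(ii) gives
\[
 \E N_i(N_i-1)\le C\ell^8n^{-1-\delta}.
\]
There are \(O(n/\ell^4)\) squares, so \eqref{eq:criterion} holds. Each \(N_i\) is
determined by the configuration within \(2r\) of \(A_i\). By
Lemma~\ref{lem:decouple}, the \(N_i\) may be replaced by independent copies. This
proves Proposition~\ref{prop:poisson} in the Ginibre case. \qed

\subsection{The spherical case}

Choose a maximal \(\ell^2\)-separated set of points \(o_i\) on the sphere. It has
\(O(n/\ell^4)\) elements. Its Voronoi cells \(V_i\) are convex, lie within distance
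\(\ell^2\) of their centres, and have perimeter \(O(\ell^2)\). Let chart \(i\) be a
stereographic chart centred at \(o_i\), and put \(R=10\ell^2\). By
Proposition~\ref{prop:compare}(b), uniformly over charts and over events determined
by the configuration in \(D_R\),
\begin{equation}\label{eq:transfer}
 \Pp\{\sigma_n\in\mathcal E\}=(1+o(1))\Pp\{\xi\in\mathcal E\}+O(n^{-10}).
\end{equation}
Geodesic distance never exceeds Euclidean distance in a chart. On \(D_R\), the two
distances and the two area forms agree up to a factor \(1+O(\ell^4/n)\). So there is
\(r'\ge r\), with \(r'/r=1+O(\ell^4/n)\), such that points of \(D_R\) at geodesic
distance at most \(r\) are at Euclidean distance at most \(r'\).

\emph{Step 1: the structure of the graph.} Let \(\mathcal H\) be the event that
\(\mathcal G(D_{3\ell^2})\) holds and that every Euclidean \(r\)-island meeting
\(D_{3\ell^2}\) is also an \(r'\)-island. For \(\xi\), the intensity of \(r\)-islands
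that are not \(r'\)-islands equals \((p_0(r)-p_0(r'))/\pi\) plus the intensity of
\(r'\)-islands that are not \(r\)-islands. The first term is \(o(1/n)\), by
\eqref{eq:increment}, \eqref{eq:pp0} and \eqref{eq:mean}. An \(r'\)-island that is
not an \(r\)-island has diameter greater than \(r\), so it is not typical. By
Proposition~\ref{prop:cell}(i), the second term is also \(o(1/n)\). Together with
\eqref{eq:G}, this gives \(\Pp\{\xi\notin\mathcal H\}=o(\ell^4/n)\). By
\eqref{eq:transfer}, with probability tending to one \(\sigma_n\in\mathcal H\) in
every chart. We work on this event.

In chart \(i\), the Euclidean islands meeting \(D_{3\ell^2}\) are then clusters for
the geodesic distance. All other points of \(D_{3\ell^2}\) lie in one geodesic
cluster \(\cM_i\), whose diameter exceeds \(r\). Suppose that \(V_i\) and \(V_j\)
touch. The cluster \(\cM_j\) has a point within \(C_0r\) of \(o_j\). In chart \(i\)
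this point lies in \(D_{3\ell^2}\) and is not in an island, so \(\cM_i=\cM_j\).

The whole graph therefore consists of one mainland and of typical islands. The
islands are more than \(\ell/2\) apart, and each is within \(C_0r\) of the mainland.
The shortest edge leaving an island thus goes to the mainland and belongs to the
tree. The number of tree edges longer than \(r\) is one less than the number of
clusters, so these edges are all of them.

\emph{Step 2: counting the islands.} Let \(A_i\) be the set of points of \(V_i\) at
distance at least \(\ell\) from \(\partial V_i\). Let \(N_i\) be the number of
Euclidean islands in chart \(i\) anchored in \(A_i\). The sets \(A_i\) are at least
\(2\ell\) apart, so no island is counted twice.

An island that meets \(V_i\) and is not counted has its anchor in chart \(i\) within
\(\ell\) of \(\partial V_i\). This region has area \(O(\ell^3)\). By \eqref{eq:mean}
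and \eqref{eq:transfer}, the probability that some island is missed is
\(O((n/\ell^4)\cdot\ell^3/n)=o(1)\).

We have \(N_i\le C\ell^4\) deterministically. So \eqref{eq:transfer} carries the
estimates for \(\E N_i\) and \(\E N_i(N_i-1)\) from \(\xi\) to \(\sigma_n\). Since
\(\sum_i|A_i|\sim\pi n\), condition \eqref{eq:criterion} holds. As before,
Lemma~\ref{lem:decouple} completes the proof of Proposition~\ref{prop:poisson}.
\qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{thm:affine} and~\ref{thm:main}]
The event \(\{c_*(T_{n,k}^4-r_n^4)\le x\}\) says that at most \(k-1\) of the edges
are longer than \(r\). So Proposition~\ref{prop:poisson} gives \eqref{eq:order}. In
particular \(T_n^4-r_n^4\) is tight, and \(T_n/r_n\to1\) in probability. Hence
\[
 4c_*r_n^3(T_n-r_n)=c_*(T_n^4-r_n^4)+o_{\Pp}(1).
\]
The leading order follows from \(r_n^4\sim(\log n)/c_*\). Finally,
\eqref{eq:increment} and \(\Psi(r_n)=L_n+o(1)\) give
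\(\Psi(T_n)-L_n=c_*(T_n^4-r_n^4)+o_{\Pp}(1)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:island}]
By \eqref{eq:order}, the probability that \(T_n>r\) tends to \(1-e^{-e^{-x}}\). On
this event, apart from a set of probability \(o(1)\),
Proposition~\ref{prop:poisson} shows that \(K_n\) is an \(\varepsilon\)-typical
island. We have \(r\sim r_n\) and \(r_n^2\sim(\log n/c_*)^{1/2}\). Letting
\(x\to-\infty\) and \(\varepsilon\to0\) proves the statements about \(K_n\).

In the Ginibre case \(B\) has nonempty interior, so on the event used above \(B_n\)
contains points of the mainland. Every other eigenvalue in \(B_n\) lies in an island
anchored in \(B_n\). As the radius increases from \(r\), such an island stays a
separate cluster until the radius reaches the length of its tree edge, and it then
joins the mainland. When \(T_n>r\), the last of these mergers occurs at \(T_n\). Let
\(x\to-\infty\) again.
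\end{proof}

\appendix
\section{Numerical bounds for the optimal annulus}\label{app}

The difference of the two sides of \eqref{eq:theta} is
\[
 Z(\theta)=\sum_{k\ge1}\frac{4^k-4k-2}{(2k+1)!}\,\theta^{2k+1}.
\]
Only the first coefficient is negative. So \(Z(\theta)/\theta^3\) increases strictly
from \(-1/3\) to \(\infty\), and there is exactly one positive root. Direct
evaluation gives \(Z(1.878)<-0.003\) and \(Z(1.880)>0.003\). Thus
\(1.878<\theta_*<1.880\).

Write \(a=a_*\), \(b=a+1\) and \(m=m_*\). From \(a=1/(e^{2\theta_*}-1)\),
\(m=(1+2a)/(4\theta_*)\) and \(c_*=\frac14(a+b)(a^2+b^2-2m)\) we obtain
\[
 0.0238<a<0.0240,\qquad0.1393<m<0.1395,\qquad0.2015<c_*<0.2019 .
\]
The function \(H\) of Lemma~\ref{lem:profile} is
\[
 H(\rho)=\frac{(\rho^2-m)^2}{4\rho}
 +\frac\rho2\Bigl(b^2-\rho^2-2m\log\frac b\rho\Bigr).
\]
We have \(\log(b/0.6)>0.5343\) and \(\log(b/0.72)<0.3523\). Replacing each
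occurrence of \(b\) and \(m\) by the less favourable end of its interval gives
\[
 H(0.6)<0.0203+0.1620<0.183,\qquad
 H(0.72)>0.0498+0.1553>0.205 .
\]
Likewise \(H(b)=(b^2-m)^2/(4b)\) lies in \((0.201,0.202)\). Hence
\(H(0.6)<H(b)<H(0.72)\), as used in Lemma~\ref{lem:profile}.

\end{document}
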